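\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\rord}{r_{<}}

\begin{document}

\title{Tight bounds for ordered Ramsey numbers of matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a graph $H$ on $\{1,\dots,n\}$, the ordered Ramsey number $\rord(H;q)$ is the least $N$ such that any $q$-coloring of the pairs from $\{1,\dots,N\}$ has a monochromatic, order-preserving copy of $H$. We prove that almost every perfect matching $M$ on $n$ vertices has $\rord(M;2)=n^{\Theta(\log n)}$, closing a gap left by Conlon, Fox, Lee and Sudakov. More generally, for each fixed $q\ge 2$, we show that the largest $q$-color ordered Ramsey number of an $n$-vertex matching is
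\[
n^{\Theta\left((\log n)^{q-1}/(\log\log n)^{q-2}\right)}.
\]
For $q\ge 3$, both the upper and the lower bound are new. We also find the order of the exponent when the interval chromatic number is restricted, over the whole range of this parameter.
\end{abstract}

\section{Introduction}

The {\it Ramsey number} of a graph $H$ is the least $N$ for which a monochromatic copy of $H$ appears however the edges of $K_N$ are colored with two colors. For sparse graphs this number is small: by a theorem of Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST}, it is linear in the number of vertices when the maximum degree is bounded.

The picture changes if copies must respect an ordering of the vertices. An {\it ordered graph} is a graph with a linearly ordered vertex set, usually $[n]=\{1,\dots,n\}$, and a {\it copy} of one ordered graph in another is an increasing map which sends edges to edges. The {\it ordered Ramsey number} $\rord(H;q)$ is the least $N$ such that each $q$-coloring of the complete graph on $[N]$ has a monochromatic copy of $H$. We write $\rord(H)$ for $\rord(H;2)$. These numbers go back to Erd\H{o}s and Szekeres~\cite{ES}, and their general theory was begun by Conlon, Fox, Lee and Sudakov~\cite{CFLS} and by Balko, Cibulka, Kr\'al and Kyn\v{c}l~\cite{BCKK}. See~\cite{B} for a survey.

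Both groups discovered that ordered Ramsey numbers can be superpolynomial for {\it matchings}, that is, graphs of maximum degree at most one. In particular, it is shown in~\cite{CFLS} that
\[
n^{c\log n/\log\log n}\le \rord(M)\le n^{\lceil\log n\rceil},
\]
where the upper bound holds for every ordered matching $M$ on $[n]$ and the lower bound for almost every perfect matching. (Logarithms are binary unless another base is shown, and ``almost every'' refers to a proportion tending to $1$ as the even integer $n$ grows.) Problem~6.2 of~\cite{CFLS} asks for this gap to be closed. Our first theorem does so, showing that the upper bound has the correct form.

\begin{theorem}\label{thm:two}
There is a constant $c>0$ such that almost every perfect matching $M$ on $[n]$ satisfies
\[
\rord(M)\ge n^{c\log n}.
\]
\end{theorem}

For $q$ colors, the upper bound in~\cite{CFLS} is $n^{(2\log n)^{q-1}}$. Li~\cite{Li} recently proved that almost every perfect matching has
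\[
\rord(M;q)\ge n^{c_q(\log n)^{q-1}/(\log\log n)^{q-1}},
\]
so the known exponents differ by a factor of order $(\log\log n)^{q-1}$. Theorem~\ref{thm:two} might suggest that the upper bound is again the truth. In fact, for $q\ge3$, neither bound is. The correct exponent is given by the function
\[
f_q(x)=\frac{(\log x)^{q-1}}{(\log\log 2x)^{q-2}}\qquad (x\ge 2).
\]

\begin{theorem}\label{thm:many}
For each $q\ge2$, there are constants $c,C>0$ such that
\[
n^{c f_q(n)}\le \rord(M;q)\le n^{C f_q(n)},
\]
where the upper bound holds for every ordered matching $M$ on $n\ge 2$ vertices and the lower bound holds for almost every perfect matching $M$ on $[n]$.
\end{theorem}

Theorem~\ref{thm:two} is the lower bound in the case $q=2$.

Finer estimates are usually stated in terms of the {\it interval chromatic number} of an ordered graph, the least number of independent intervals needed to cover its vertices. If $H$ is $d$-degenerate, with $n$ vertices and interval chromatic number $\chi$, then $\rord(H)\le n^{O(d\log\chi)}$ by~\cite[Theorem~1.3]{CFLS}. Balko and Grinerov\'a~\cite{BG} extended this to $\rord(H;q)\le n^{O_{d,q}((\log\chi)^{q-1})}$. For matchings, we determine the dependence on $\chi$ throughout its range.

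\begin{theorem}\label{thm:chi}
For each $q\ge2$, there are constants $c,C>0$ such that the following hold whenever $2\le\chi\le n$.
\begin{itemize}
\item[(i)] Every ordered matching $M$ on $[n]$ with interval chromatic number at most $\chi$ satisfies $\rord(M;q)\le n^{Cf_q(\chi)}$.
\item[(ii)] If $n$ is even, some perfect matching $M$ on $[n]$ with interval chromatic number at most $\chi$ satisfies $\rord(M;q)\ge n^{cf_q(\chi)}$.
\end{itemize}
\end{theorem}

Since $f_2(\chi)=\log\chi$, part (ii) shows that the bound $n^{O(d\log\chi)}$ is tight, up to the constant in the exponent, for every fixed $d\ge1$. It also bears on a question of Gishboliner and Li~\cite{GL}, who proved that $\rord(F)=O(n^{1+\lceil\log\chi\rceil})$ for ordered forests $F$ and asked for the best possible exponent. That exponent has order $\log\chi$.

We prove the upper bounds in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Some further consequences are collected in Section~\ref{sec:further}, and Section~\ref{sec:open} lists the questions that we leave open. For sets of vertices, $A<B$ means that all of $A$ precedes all of $B$. We write $K_a(b)$ for the ordered complete $a$-partite graph whose parts are intervals of size $b$. The constants in our proofs have not been optimized.

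\section{Upper bounds}\label{sec:upper}

Fix $2\le\chi\le n$ and an ordered matching $M$ on $[n]$ with interval chromatic number at most $\chi$, so that $M$ is contained in $K_\chi(n)$. We may assume that $M$ has an edge, since otherwise $\rord(M;q)=n$. For $j\ge1$ and $a\ge2$, let $R_j(a)$ be the least $N$ such that every coloring of the complete graph on $[N]$ with colors $1,\dots,j+1$ contains either a copy of $M$ in one of the first $j$ colors or a $K_a$ in the last color. Then
\[
R_1(2)=n,\qquad R_q(2)=\rord(M;q),\qquad R_j(a)\ge\max\{a,n\}.
\]

We first recall how a clique can be upgraded to a family of large sets. This is the reduced graph argument of~\cite[Lemma~2.5]{CFLS}, and it is the only place where we need $M$ to be a matching.

\begin{lemma}\label{lem:blocks}
Let $b\ge2$ and $y\ge1$ be integers. Suppose that the pairs from an ordered set $S$ of size $R_j(b)\,y$ are colored, with no copy of $M$ in any of the colors $1,\dots,j$. Then $S$ has subsets $S_1<\dots<S_b$ of size $y$ such that no edge between two of them has a color in $[j]$.
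\end{lemma}

\begin{proof}
Cut $S$ into $R_j(b)$ intervals of size $y$. If some edge between two intervals has a color in $[j]$, give this pair of intervals one such color. Otherwise, give it color $j+1$. As the edges of $M$ are disjoint, a copy of $M$ in a color $i\le j$ among the intervals would lift to a copy in color $i$ in $S$. So there are $b$ intervals with all pairs in color $j+1$, as required.
\end{proof}

The earlier upper bounds build a clique in the last color by repeated doubling, at a cost of about $\log \chi$ applications of Lemma~\ref{lem:blocks} for each doubling. We will see that a clique of order about $\log\chi$ costs no more than a single edge, up to a constant factor. The proof interleaves Lemma~\ref{lem:blocks} with the neighborhood argument of Erd\H{o}s and Szekeres~\cite{ES}. A saving of the same kind lies behind the $\log\log$ improvement on the Erd\H{o}s--Hajnal bound by Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS}.

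\begin{theorem}\label{thm:rec}
For all integers $j\ge1$ and $a,b\ge2$,
\[
R_{j+1}(a)\le R_j(b)^{5(a+\lceil\log_b\chi\rceil)}.
\]
\end{theorem}

\begin{proof}
Put $h=\lceil\log_b\chi\rceil$ and $Q=R_j(b)\,b^hn$. Consider a coloring with colors $1,\dots,j+2$ which has no copy of $M$ in the first $j$ colors. Call color $j+1$ red and color $j+2$ blue. We claim that, for $0\le r\le h$ and $u\ge1$, every set $S$ of $nQ^{r+u}$ vertices contains a red $K_{b^r}(n)$ or a blue $K_u$.

We use induction on $r+u$. The claim is trivial if $r=0$ or $u=1$, so let $r\ge1$ and $u\ge2$, and suppose that $S$ has no blue $K_u$. Put $y=nQ^{r+u-1}$. If some vertex of $S$ has $y$ blue neighbors in $S$, then these neighbors span no blue $K_{u-1}$, and the claim for $(r,u-1)$ gives a red $K_{b^r}(n)$. We may therefore assume that every vertex of $S$ has fewer than $y$ blue neighbors in $S$.

Since $|S|=R_j(b)\cdot b^hny$, Lemma~\ref{lem:blocks} gives subsets $S_1<\dots<S_b$ of size $b^hny$ with only red and blue edges between them. We choose a red $K_{b^{r-1}}(n)$ in each of these sets in turn. When we reach $S_i$, fewer than $b^hn$ vertices have been chosen, so at most $(b^hn-1)y$ vertices of $S_i$ send a blue edge to a chosen vertex. At least $y$ vertices of $S_i$ are thus joined in red to everything chosen so far. By the claim for $(r-1,u)$, they contain a red $K_{b^{r-1}}(n)$, which we take as the next copy. Together, the $b$ copies form a red $K_{b^r}(n)$. This proves the claim.

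As $K_{b^h}(n)$ contains $M$, we obtain $R_{j+1}(a)\le nQ^{a+h}$. Finally, $b^h\le b\chi\le bn$ and $b,n\le R_j(b)$, so $Q\le R_j(b)^4$ and $R_{j+1}(a)\le R_j(b)^{4(a+h)+1}$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:many} and~\ref{thm:chi}]
Let $a=\lceil\sqrt{\log 2\chi}\,\rceil\ge2$. Theorem~\ref{thm:rec} with $j=1$ and $b=2$ gives
\[
\log R_2(a)\le 5(a+\lceil\log\chi\rceil)\log n=O(\log\chi\cdot\log n).
\]
For $j\ge2$, we apply it with $b=a$. Since $\log a\ge\frac12\log\log2\chi$, this gives
\[
\frac{\log R_{j+1}(a)}{\log R_j(a)}\le 5(a+\lceil\log_a\chi\rceil)=O\left(\frac{\log\chi}{\log\log 2\chi}\right).
\]
Hence $\rord(M;q)=R_q(2)\le R_q(a)\le n^{O_q(f_q(\chi))}$. This is Theorem~\ref{thm:chi}(i), and taking $\chi=n$ gives the upper bound in Theorem~\ref{thm:many}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

An ordered graph $G$ contains an ordered graph $F$ on $[p]$ as an {\it interval minor} if there are nonempty sets $B_1<\dots<B_p$ of vertices of $G$, called {\it blocks}, such that $G$ has an edge between $B_i$ and $B_j$ whenever $ij$ is an edge of $F$. If $G$ has a copy of $M$, then every interval minor of $M$ is an interval minor of $G$. As in~\cite{CFLS,Li}, it is therefore enough to find colorings which avoid a suitable interval minor. All of our lower bounds come from the following result.

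\begin{theorem}\label{thm:coloring}
Let $q\ge2$ and $\ell\ge4$ be integers, and put
\[
k=2^{7q^2\ell},\qquad T=\ell\lfloor \ell/\log\ell\rfloor^{q-2}-1.
\]
For every integer $s\ge k$, there is a $q$-coloring of the complete graph on $[s^T]$ in which no color class contains $K_{k^2}(s^{11})$ as an interval minor.
\end{theorem}

The two-colorings in~\cite{BCKK,CFLS} are formed by repeatedly substituting a Ramsey coloring into itself. Each round multiplies the order of the largest monochromatic clique by about $\log n$, so only about $\log n/\log\log n$ rounds are possible. We also take the vertices to be the leaves of a tree, but we leave most pairs undecided at each level. A few random pairs of subtrees are marked, and a mark forbids one color between its two subtrees. The main point is that cliques of decided pairs then grow by only a constant factor per level. The use of random pairs of intervals on all scales is inspired by Fox's construction for Stanley--Wilf limits~\cite{F}. The idea of treating $q$ colors by ruling out one color at a time, on $q-1$ increasing scales, appears in a different form in Li's proof~\cite{Li}.

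Fix $q,\ell,k,T$ and $s$ as in Theorem~\ref{thm:coloring}. Since $T+1\le\ell^{q-1}\le2^{q\ell}$, we have
\begin{equation}\label{eq:sizes}
\max\{q,\,T+1\}\le k\le s.
\end{equation}
A {\it node} is a word of length at most $T$ over the alphabet $[s]$, and its {\it level} $|x|$ is its length. The vertices of our complete graph are the $s^T$ nodes on level $T$, in lexicographic order. A node $x$ is {\it below} $v$ if $v$ is a prefix of $x$, possibly with $x=v$. The {\it meet} of a nonempty set of nodes is its longest common prefix.

From now on, a {\it pair} is a set of two distinct nodes on the same level. If the pair $\{x,y\}$ has meet $v$, its {\it height} is $|x|-|v|$, an integer between $1$ and $T$. We say that $\{x,y\}$ is {\it below} the pair $\{x',y'\}$ if $x$ is below $x'$ and $y$ is below $y'$. In this case, the two pairs have the same meet. Deleting the last letters from a pair of height at least $2$ gives its {\it parent}, a pair whose height is smaller by one.

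For each node $v$ and each $1\le d\le T-|v|$, let $V_{v,d}$ be the set of the $s^d$ nodes below $v$ on level $|v|+d$. Call a graph on $V_{v,d}$ {\it sparse} if, for all $1\le j\le s$, every set of $j$ vertices spans fewer than $2dj$ edges.

\begin{lemma}\label{lem:sparse}
The random graph on $V_{v,d}$ with edge probability $s^{-2}$ is sparse with probability at least $1/2$.
\end{lemma}

\begin{proof}
For $1\le j\le s$, the probability that some $j$ vertices span at least $2dj$ edges is at most
\[
s^{dj}\binom{\binom j2}{2dj}s^{-4dj}\le s^{dj}\left(\frac{ej}{4d}\right)^{2dj}s^{-4dj}\le s^{-dj}.
\]
The sum of these bounds is at most $1/(s-1)\le1/2$.
\end{proof}

Independently for all $v$ and $d$, let $G_{v,d}$ be this random graph conditioned on being sparse, and give each of its edges an independent, uniformly random {\it label} from $[q]$. A pair with meet $v$ and height $d$ is {\it marked} if it is an edge of $G_{v,d}$. A pair is {\it $t$-covered} if it is below a marked pair of height at least $t$.

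The next lemma is the heart of the proof. It uses only sparseness, so it holds for every outcome of the random choices. Given a set of nodes, we locate a place in the tree below which the set spreads out at a geometric rate. Sparseness deteriorates only linearly with the depth, so the marks cannot cover all the pairs which separate at that place.

\begin{lemma}\label{lem:clique}
Let $t$ and $t'$ be positive integers and let $X$ be a set of at most $s$ nodes on one level. If every pair in $X$ is $t$-covered and has height at most $t'$, then
\[
|X|\le(2t)^{7t'/t}.
\]
\end{lemma}

\begin{proof}
We may assume that $|X|\ge2$. Let $i$ be the level of $X$ and put $\lambda=(2t)^{7/t}$. For a node $u$ with $|u|\le i$, let $w(u)$ be the number of elements of $X$ below $u$. Among these nodes, choose $v$ to maximize $w(v)\lambda^{|v|}$.

Suppose first that $|v|=i$, so that the maximum is $\lambda^i$. The meet $z$ of $X$ is also the meet of some pair in $X$, so $i-|z|\le t'$. Since $|X|\lambda^{|z|}=w(z)\lambda^{|z|}\le\lambda^i$, we get $|X|\le\lambda^{t'}$, as required.

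It remains to rule out the case $|v|<i$. By the choice of $v$,
\begin{equation}\label{eq:decay}
w(u)\le\lambda^{-d}w(v)\qquad\text{for all $1\le d\le i-|v|$ and $u\in V_{v,d}$.}
\end{equation}
Let $P$ be the number of pairs in $X$ with meet $v$. Applying~\eqref{eq:decay} with $d=1$ gives
\[
P=\frac12\Big(w(v)^2-\sum_{u\in V_{v,1}}w(u)^2\Big)\ge\frac12\left(1-\lambda^{-1}\right)w(v)^2.
\]
On the other hand, each of these pairs is below an edge of $G_{v,d}$ for some $d$ with $t\le d\le i-|v|$. Fix such a $d$. At most $s$ nodes $u\in V_{v,d}$ have $w(u)>0$. By sparseness, every nonempty set of these nodes induces a subgraph of $G_{v,d}$ with a vertex of degree less than $4d$. The edges among them can therefore be oriented so that all outdegrees are at most $4d$. By~\eqref{eq:decay}, the number of pairs in $X$ below edges of $G_{v,d}$ is
\[
\sum_{uu'\in E(G_{v,d})}w(u)w(u')\le\sum_{u\in V_{v,d}}w(u)\cdot4d\lambda^{-d}w(v)=4d\lambda^{-d}w(v)^2.
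\]
Summing over $d$ and using $t+j\le t(j+1)$, we find that
\[
\frac{P}{w(v)^2}\le4\sum_{d\ge t}d\lambda^{-d}\le4t\lambda^{-t}\sum_{j\ge0}(j+1)\lambda^{-j}=\frac{4t\lambda^{-t}}{(1-\lambda^{-1})^2}.
\]
The two estimates for $P$ give $(1-\lambda^{-1})^3\le8t\lambda^{-t}=1/(16t^6)$. However, $\lambda\ge e^{1/t}\ge1+1/t$, so $(1-\lambda^{-1})^3\ge1/(8t^3)$. This is a contradiction.
\end{proof}

We now use the marks to forbid colors. Put $g=\lfloor\ell/\log\ell\rfloor\ge2$ and define
\[
t_1=1,\qquad t_j=\ell g^{j-2}\quad(2\le j\le q),
\]
so that $t_1<t_2<\dots<t_q=T+1$. These numbers are chosen to satisfy
\begin{equation}\label{eq:scales}
(2t_j)^{7t_{j+1}/t_j}\le2^{7q\ell}\qquad(1\le j\le q-1).
\end{equation}
Indeed, the left side is $2^{7\ell}$ for $j=1$. For $j\ge2$, we have $2t_j\le\ell^q$ and $t_{j+1}/t_j=g\le\ell/\log\ell$. The fact that the first ratio $t_2/t_1$ can be as large as $\ell$, while the others lose a factor of $\log\ell$, accounts for the exponent $q-2$ in $f_q$.

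The {\it capacity} of a pair of height $d$ is the index $j\in[q-1]$ with $t_j\le d<t_{j+1}$. Working down the tree, we assign to each pair a {\it list} $L(x,y)\subseteq[q]$ of forbidden colors, as follows.
\begin{itemize}
\item A pair {\it inherits} the list of its parent, or the empty list if it has height $1$.
\item A pair is {\it open} if the size of its inherited list is less than its capacity, and {\it closed} otherwise.
\item The list of an open, marked pair consists of the inherited list together with its label. Every other pair keeps the inherited list.
\end{itemize}
The capacity of a pair is at least that of its parent. By induction, the size of each list is at most the capacity of its pair, and hence at most $q-1$. We may therefore give each pair $\{x,y\}$ on level $T$ a color outside $L(x,y)$. Any such choice will do. Since lists are inherited,
\begin{equation}\label{eq:forbid}
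\text{if $c\in L(x,y)$, then no edge below the pair $\{x,y\}$ has color $c$.}
\end{equation}

A mark has no effect on a closed pair, so we need to know that open pairs are plentiful. This, too, holds for every outcome.

\begin{lemma}\label{lem:open}
Every set of $k$ nodes on one level contains an open pair.
\end{lemma}

\begin{proof}
We first observe that a closed pair of capacity $j$ is $t_j$-covered. Its inherited list has $j$ elements, so it is below a pair at which the size of the list increased from $j-1$ to $j$. That pair is marked and open. In particular, it has capacity at least $j$, and hence height at least $t_j$.

Now let $X$ be a set of $k$ nodes on one level, and suppose that all its pairs are closed. For $x,y\in X$ and $j\in[q]$, write $x\sim_jy$ if $x=y$ or $\{x,y\}$ has height less than $t_j$. This says that $x$ and $y$ agree outside their last $t_j-1$ letters, so $\sim_j$ is an equivalence relation. The classes of $\sim_1$ are singletons, and $X$ is a single class of $\sim_q$.

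For $j<q$, consider a class of $\sim_{j+1}$ and pick one node from each of the $\sim_j$-classes inside it. Any two of these nodes form a closed pair of capacity $j$, which is $t_j$-covered and has height less than $t_{j+1}$. As $k\le s$, Lemma~\ref{lem:clique} and~\eqref{eq:scales} show that we have picked at most $2^{7q\ell}$ nodes. It follows that $|X|\le2^{7q(q-1)\ell}<k$, a contradiction.
\end{proof}

Randomness now ensures that each color is forbidden somewhere in any large enough family of nodes. Put $m=s^7$.

\begin{lemma}\label{lem:hit}
With positive probability, the following holds. For every color $c$, every level $i$ and all pairwise disjoint sets $X_1,\dots,X_k$ of $m$ nodes on level $i$, there is a pair $\{x,y\}$, with $x$ and $y$ in two different sets $X_a$, such that $c\in L(x,y)$.
\end{lemma}

\begin{proof}
Fix $c$, $i$ and $X_1,\dots,X_k$, and call a pair {\it crossing} if its nodes lie in two different sets $X_a$. Condition on all the labeled graphs $G_{v,d}$ with $|v|+d<i$. This determines which pairs on level $i$ are open. By Lemma~\ref{lem:open}, each of the $m^k$ ways to select one node from every $X_a$ includes an open pair. A crossing pair is included in $m^{k-2}$ selections, so there are at least $m^2$ open crossing pairs. It is enough for one of them to be marked with label $c$.

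Group these pairs according to their meets. There are fewer than $km$ groups, because the meet of any two nodes of $X_1\cup\dots\cup X_k$ is also the meet of two consecutive nodes of this set. Suppose that the group with meet $v$ has $p_v$ pairs. Their marks are decided by $G_{v,i-|v|}$. By Lemma~\ref{lem:sparse}, conditioning on sparseness at most doubles the probability of any event. So the probability that none of these $p_v$ pairs is marked with label $c$ is at most $2(1-1/(qs^2))^{p_v}$. The labeled graphs $G_{v,i-|v|}$ are independent of each other and of those on which we conditioned. Using~\eqref{eq:sizes}, the probability of failure for our fixed choice is thus at most
\[
2^{km}\left(1-\frac1{qs^2}\right)^{m^2}\le2^{sm}e^{-m^2/s^3}=2^{sm}e^{-s^4m}.
\]
There are at most $qT\cdot s^{Tkm}\le s^{2+s^2m}$ choices for $c$, $i$ and $X_1,\dots,X_k$. Since $s^{2+s^2m}2^{sm}\le e^{s^3m}$, the total probability of failure is less than $1$.
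\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Fix an outcome with the property in Lemma~\ref{lem:hit}, and color the edges as described above. Suppose that color $c$ contains $K_{k^2}(s^{11})$ as an interval minor. We then have $k^2$ groups of $s^{11}$ blocks, with an edge of color $c$ between any two blocks from different groups.

Each node $v$ is the meet of at most $s$ blocks. This is clear if $|v|=T$. If $|v|<T$, a block with meet $v$ has vertices below at least two of the $s$ nodes of $V_{v,1}$. So if $B<B'$ both have meet $v$, the first vertices of $B$ and $B'$ are below different nodes of $V_{v,1}$, which gives the bound.

We can therefore greedily select $km$ blocks from each group so that all the selected blocks have distinct meets. Indeed, we select $k^3m\le s^{10}$ blocks in total, so at each step the meets already in use exclude fewer than $s^{11}$ blocks. There are $T+1\le k$ levels. Hence each group has $m$ selected blocks whose meets lie on a common level, and this level is the same for some $k$ of the $k^2$ groups.

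The meets of these blocks form disjoint sets $X_1,\dots,X_k$ of $m$ nodes on one level. By Lemma~\ref{lem:hit}, there are two blocks from different groups whose meets $x$ and $y$ satisfy $c\in L(x,y)$. By~\eqref{eq:forbid}, no edge between these blocks has color $c$. This contradiction completes the proof.
\end{proof}

It remains to find matchings which contain the excluded interval minor.

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:two}, \ref{thm:many} and~\ref{thm:chi}]
Let $n$ be even and $2\le\chi\le n$. If $\chi$ is bounded in terms of $q$, then so is $f_q(\chi)$. In that case, Theorem~\ref{thm:chi}(ii) follows from the trivial bound $\rord(M;q)\ge n$, applied to any perfect matching of interval chromatic number $2$. We may therefore assume that $\chi$ is large.

Put $s=\lfloor n^{1/30}\rfloor$ and let $\ell$ be the largest integer for which $k=2^{7q^2\ell}$ is at most $\min\{s,\sqrt\chi\}$. As $\chi\le n$, we have $\ell=\Theta_q(\log\chi)$, and in particular $\ell\ge4$. The parameter $T$ in Theorem~\ref{thm:coloring} is then $\Theta_q(f_q(\chi))$. Let $F=K_{k^2}(s^{11})$, which has at most $s^{13}$ vertices. By Theorem~\ref{thm:coloring}, every ordered graph $M$ which contains $F$ as an interval minor satisfies
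\[
\rord(M;q)>s^T=n^{\Omega_q(f_q(\chi))}.
\]

To prove Theorem~\ref{thm:chi}(ii), replace each vertex of $F$ by an interval whose size is its degree. Replace each edge of $F$ by one edge between the corresponding intervals, using every new vertex once. This gives a perfect matching on at most $s^{26}\le n$ vertices which contains $F$ as an interval minor and splits into $k^2\le\chi$ independent intervals. To reach exactly $n$ vertices, extend the first and last of these $k^2$ intervals by equally many vertices and match the two extensions to each other.

For Theorems~\ref{thm:two} and~\ref{thm:many}, take $\chi=n$. By~\cite[Lemma~2.2]{CFLS}, almost every perfect matching on $[n]$ has an edge between every two disjoint intervals of size at least $4\sqrt{n\log n}$. For large $n$, we can cut $[n]$ into $s^{13}$ intervals of size at least $\lfloor n^{17/30}\rfloor\ge4\sqrt{n\log n}$. So almost every perfect matching contains $K_{s^{13}}$, and hence $F$, as an interval minor.
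\end{proof}

\section{Further remarks}\label{sec:further}

\subsection{Matchings versus cliques}

Let $\rord(M,K_a)$ be the least $N$ which forces a red copy of $M$ or a blue $K_a$. Theorem~2.1 of~\cite{CFLS} gives $\rord(M,K_a)\le n^{\lceil\log a\rceil}$ for every ordered matching $M$ on $[n]$. Our construction shows that this exponent also has the right order.

\begin{proposition}
There is a constant $c>0$ such that almost every perfect matching $M$ on $[n]$ satisfies $\rord(M,K_a)\ge n^{c\log a}$ for all $2\le a\le n$.
\end{proposition}

\begin{proof}
Since $\rord(M,K_a)\ge n$, we may assume that $a$ is large. Take $q=2$ and $s=\lfloor n^{1/30}\rfloor$, and let $\ell$ be the largest integer with $k=2^{28\ell}\le\min\{s,a\}$. Then $T=\ell-1=\Theta(\log a)$. In the coloring of Theorem~\ref{thm:coloring}, make an edge blue only when red is on its list. Every blue edge is then $1$-covered. As $2^{7T}<k\le s$, Lemma~\ref{lem:clique} shows that there is no blue $K_k$, and so no blue $K_a$. There is also no red copy of any matching with a $K_{s^{13}}$ interval minor, and almost every perfect matching on $[n]$ has one.
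\end{proof}

\subsection{Complete interval minors}

Bourneuf, Cocquet, Tang and Thomass\'e~\cite[Lemmas~24 and~25]{BCTT} studied the order of the largest monochromatic complete interval minor that is guaranteed in a two-coloring of the complete graph on $[N]$. They showed that it lies between $2^{\sqrt{\log N}-1}$ and $2^{2\sqrt{\log N\log\log N}}$. Our results show that it is $2^{\Theta(\sqrt{\log N})}$.

More generally, for fixed $q$, the least $N$ which forces a monochromatic $K_n$ interval minor in every $q$-coloring is $n^{\Theta(f_q(n))}$. For the upper bound, apply Theorem~\ref{thm:many} to a matching on $n(n-1)$ vertices with a $K_n$ interval minor. For the lower bound, note that the coloring used to prove Theorem~\ref{thm:many} has no monochromatic $K_{s^{13}}$ interval minor, where $s^{13}\le n$.

\subsection{Oriented Ramsey numbers}

The $q$-color {\it oriented Ramsey number} of an acyclic digraph $D$ is the least $N$ such that every $q$-colored tournament on $N$ vertices has a monochromatic copy of $D$. Lower bounds transfer to this setting by a known reduction~\cite{FHW,Li}. Given a matching $M$ on $[n]$, form $D$ by adding the path $1,2,\dots,n$ and directing all edges forwards. Any copy of $D$ in a transitive tournament preserves the order, so the oriented Ramsey number of $D$ is at least $\rord(M;q)$. Thus, for $q\ge2$, there are $n$-vertex acyclic digraphs of maximum degree $3$ whose oriented Ramsey number is $n^{\Omega_q(f_q(n))}$. This improves the exponent in~\cite{Li} by a factor of order $\log\log n$.

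\section{Open problems}\label{sec:open}

Our bounds determine each exponent only up to a constant factor, and the constant in Theorem~\ref{thm:two} that comes from our proof is very small.

\begin{problem}
Let $\rho(n)$ be the maximum of $\rord(M)$ over all ordered matchings $M$ on $[n]$. Does $\log\rho(n)/\log^2n$ converge and, if so, to what limit?
\end{problem}

For two colors, matchings are as bad as any graphs of bounded degeneracy, up to a constant factor in the exponent. We do not know whether this remains true for more colors, since Lemma~\ref{lem:blocks} relies on the edges of $M$ being disjoint. For fixed $d$ and $q\ge3$, the upper bound of~\cite{BG} exceeds our lower bound by a factor of order $(\log\log n)^{q-2}$ in the exponent.

\begin{problem}
For fixed $d$ and $q\ge3$, does every $d$-degenerate ordered graph $H$ on $n$ vertices satisfy $\rord(H;q)\le n^{O(f_q(n))}$?
\end{problem}

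Finally, our construction makes no use of degrees larger than one. It therefore says nothing about the factor $d$ in the bound $\rord(H)\le n^{O(d\log n)}$ from~\cite{CFLS}.

\begin{problem}
Is there a function $\gamma(d)$ tending to infinity such that, for each $d$ and all large $n$, some $d$-degenerate ordered graph $H$ on $n$ vertices has $\rord(H)\ge n^{\gamma(d)\log n}$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{B}
M. Balko, A survey on ordered Ramsey numbers, arXiv:2502.02155, 2025.

\bibitem{BCKK}
M. Balko, J. Cibulka, K. Kr\'al and J. Kyn\v{c}l, Ramsey numbers of ordered graphs, {\it Electron. J. Combin.} {\bf 27} (2020), Paper 1.16.

\bibitem{BG}
M. Balko and K. Grinerov\'a, A general upper bound on multicolor ordered Ramsey numbers, arXiv:2609.28075, 2026.

\bibitem{BCTT}
R. Bourneuf, J. Cocquet, C. Tang and S. Thomass\'e, A polynomial-time approximation algorithm for complete interval minors, in {\it APPROX/RANDOM 2025}, LIPIcs {\bf 353}, 15:1--15:23. Lemma numbers refer to arXiv:2505.05997.

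\bibitem{BNSS}
M. Buci\'c, T. Nguyen, A. Scott and P. Seymour, Induced subgraph density. I. A loglog step towards Erd\H{o}s--Hajnal, {\it Int. Math. Res. Not.} (2024), 9991--10004.

\bibitem{CRST}
V. Chv\'atal, V. R\"odl, E. Szemer\'edi and W. T. Trotter, The Ramsey number of a graph with bounded maximum degree, {\it J. Combin. Theory Ser. B} {\bf 34} (1983), 239--243.

\bibitem{CFLS}
D. Conlon, J. Fox, C. Lee and B. Sudakov, Ordered Ramsey numbers, {\it J. Combin. Theory Ser. B} {\bf 122} (2017), 353--383.

\bibitem{ES}
P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, {\it Compos. Math.} {\bf 2} (1935), 463--470.

\bibitem{F}
J. Fox, Stanley--Wilf limits are typically exponential, arXiv:1310.8378, 2013.

\bibitem{FHW}
J. Fox, X. He and Y. Wigderson, Ramsey numbers of sparse digraphs, {\it Israel J. Math.} {\bf 263} (2024), 1--48.

\bibitem{GL}
L. Gishboliner and X. Li, Upper bounds for ordered Ramsey numbers of forests and bounded-degree graphs, arXiv:2609.38828, 2026.

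\bibitem{Li}
X. Li, Multicolor Ramsey numbers of ordered matchings, arXiv:2609.08157, 2026.

\end{thebibliography}

\end{document}
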